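\documentclass[]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}

\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\O{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\e{{\varepsilon}}
\newcommand{\gequ}{\geqslant}
\newcommand{\lequ}{\leqslant}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Standard Conjectures for Rationally Connected Arithmetic Varieties]
{Standard Conjectures for Rationally Connected Arithmetic Varieties
and Cycles of Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

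Fix a connected regular scheme $X$ which is projective and flat over
$\Z$, of relative dimension $d$. We refer to $X$ as an arithmetic
variety. A hermitian line bundle $\ov{M}=(M,\|\cdot\|)$ on $X$ is
arithmetically ample if $M$ is ample, the curvature $\mu=c_1(\ov{M})$
is a K\"ahler form, and for large $n$ the group $H^0(X,M^{\otimes n})$
is spanned by sections of supremum norm less than one (see \cite{Z1}).
Given such a bundle, write $\wh{L}$ for the class $\wh{c}_1(\ov{M})$
in the real arithmetic Chow ring. The arithmetic standard conjectures
of Gillet and Soul\'e \cite{GS2}, in the sharp form of
\cite[\S 5.3]{S}, make the following prediction for $2p\lequ d+1$.

\begin{conj}
\label{conj1}
{\em (a)} (Hard Lefschetz) Multiplication by $\wh{L}^{d+1-2p}$ maps
$\wh{CH}^p(X)_{\R}$ bijectively onto $\wh{CH}^{d+1-p}(X)_{\R}$.

\noindent
{\em (b)} (Hodge index) The quadratic form
$(-1)^p\,\wh{\deg}(x^2\,\wh{L}^{d+1-2p})$ is positive definite on the
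kernel of $\wh{L}^{d+2-2p}$ in $\wh{CH}^p(X)_{\R}$.
\end{conj}

The case $d=1$ rests on the theorem of Faltings \cite{F} and Hriljac
\cite{H}. For $p=1$ and any $d$, Moriwaki \cite{M} proved (b) and the
injectivity in (a). In higher codimension the conjecture is known for
projective spaces, by K\"unnemann \cite{K1}, and for the Grassmannian
$G(2,N)$ with its natural metric, by Kresch and Tamvakis \cite{KT}.
It holds for flag schemes and similar cellular schemes once the metric
is multiplied by a small constant \cite{KM}, \cite{T}. All of these
examples have good reduction and explicitly known Chow rings. The
general theory of \cite{T}, \cite{BGS}, \cite{K3}, \cite{Z2} allows bad
reduction, but it depends on conjectures about cycles in the special
fibers and on Beilinson's conjectures for regulators and heights.

Here we obtain unconditional results under a hypothesis which involves
only the complex variety $X_{\C}$. Say that $CH_0(X_{\C})$ is
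{\em supported on a curve} (respectively, {\em on a surface}) if it is
generated by the points of a closed subset of dimension at most one
(respectively, two). The first condition holds when the components of
$X_{\C}$ are rationally connected, and in particular when they are
Fano varieties.

\begin{thm}
\label{main}
Let $X$ be an arithmetic variety such that $CH_0(X_{\C})$ is supported
on a curve, and let $\ov{M}$ be any arithmetically ample hermitian line
bundle on $X$.
\begin{itemize}
\item[(i)] If $d\lequ 3$, both parts of Conjecture \ref{conj1} hold for
all $p$.
\item[(ii)] For every $d$, both parts hold for $p\lequ 1$.
\item[(iii)] If $d\gequ 4$ and $p=2$, then {\em (b)} and the
injectivity in {\em (a)} hold for $(M,e^{-t/2}\|\cdot\|)$ for all large
$t$. They hold for $\ov{M}$ itself if the classes of the codimension
two cycles of $X_{\Q}$ lie in $c_1(M)\cdot H^2(X(\C),\R)$.
\end{itemize}
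\end{thm}

Thus the whole conjecture is true for every regular projective model of
every rationally connected threefold. Nothing is assumed about the
special fibers, which may be nonreduced and badly singular, and the
intermediate Jacobian may have positive Mordell--Weil rank. For
rationally connected fourfolds we get (b) in all codimensions after
scaling the metric. For surfaces, Bloch's conjecture (announced in
\cite{O}, and not used below) says that our hypothesis amounts to
$p_g=0$.

Two of the ingredients apply to all arithmetic varieties. Theorem
\ref{local} is an index theorem for codimension two cycles in a fiber
of an arbitrary regular model. The problem of going beyond semistable
models in this subject is raised in \cite[\S 1.1]{Z2}. Theorem
\ref{global} proves the weak inequality in (b) for $p=2$ on all classes
whose generic fiber is algebraically equivalent to a hyperplane section
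of a divisor.

We fall short of the general conjecture. Our method says nothing about
cycles of infinite order in the Griffiths group or about the index
problem for $p\gequ 3$. We also cannot remove the scaling in (iii) when
$H^4$ contains primitive algebraic classes, as it does for
Grassmannians other than projective spaces.

In Section \ref{diag} we spread the Bloch--Srinivas decomposition of
the diagonal \cite{BS} over $\Z$ and deduce that numerically trivial
arithmetic cycles of codimension $2$ or $d$ vanish. Section \ref{two}
reduces Theorem \ref{main} to the index theorem for vertical cycles,
and Section \ref{vert} contains the proof of the latter.

\section{Arithmetic cycles and the decomposition of the diagonal}
\label{diag}

From now on Chow groups have real coefficients, and we omit the
subscript $\R$. As in \cite{GS1}, $\omega(x)$ is the curvature of an
arithmetic class $x$, and $a(\eta)$ is the class attached to a form
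$\eta$, so that $a(\eta)\,x=a(\eta\wedge\omega(x))$. Forms are real and
satisfy the usual condition under complex conjugation. We put
$L=c_1(M)$, write $x_{\Q}$ for the image of $x$ in $CH^*(X_{\Q})$, and
abbreviate $\wh{\deg}(xy)$ to $(x\cdot y)$. The notation $x\equiv 0$
means that $(x\cdot y)=0$ for all $y$ of complementary codimension.

Let $A^p\subset\wh{CH}^p(X)$ consist of those $x$ for which $x_{\Q}$ is
a real combination of cycles that are algebraically trivial over
$\ov{\Q}$. The Arakelov group $CH^p(\ov{X})$ consists of the classes
with $\mu$-harmonic curvature. Together with the image of $a$ it spans
$\wh{CH}^p(X)$. It has finite dimension whenever $CH^p(X)$ does, which
is always the case for $p=1$.

Suppose $d\gequ 1$, and set
$\langle\xi,\xi'\rangle=(\xi\cdot\xi'\cdot\wh{L}^{d-1})$ on
$\wh{CH}^1(X)$. We have $\langle\wh{L},\wh{L}\rangle>0$, and Moriwaki's
theorem \cite[Thm.\ A]{M} states that this form is negative definite on
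$\wh{L}^{\perp}$. It is therefore nondegenerate on every subspace
containing $\wh{L}$. The class $\nu=a(1)$ satisfies $\nu^2=0$ and
$\langle\nu,\wh{L}\rangle>0$.

\begin{lemma}
\label{div}
{\em a)} If $\xi\in\nu^{\perp}$ then $\langle\xi,\xi\rangle\lequ 0$,
with equality only for $\xi\in\R\nu$.

\noindent
{\em b)} If $\xi\in\nu^{\perp}$ then some element of $\xi+A^1$ is
orthogonal to $A^1$.

\noindent
{\em c)} For each $y\in\wh{CH}^d(X)$ there is a unique
$\xi\in\wh{CH}^1(X)$ with $y\equiv\wh{L}^{d-1}\xi$.
\end{lemma}

\begin{proof}
For (a), add to $\xi$ the multiple of $\nu$ which puts it in
$\wh{L}^{\perp}$. This leaves $\langle\xi,\xi\rangle$ unchanged.

In (b) we may suppose that $\omega(\xi)$ is harmonic. The harmonic form
$\omega(\xi)\mu^{d-1}$ has the same integral over all components of
$X(\C)$, since these are conjugate. As $\xi\perp\nu$, the form
vanishes, and $\xi$ is orthogonal to the image of $a$. The classes of
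zero curvature form a finite dimensional subspace of $\nu^{\perp}$,
with radical $\R\nu$ by (a). Subtracting one of them, we make $\xi$
orthogonal to all of them. These classes and the image of $a$ span
$A^1$.

In (c), solving a Laplace equation and subtracting a class
$\wh{L}^{d-1}a(h)$ reduces us to the case where $\omega(y)$ is
harmonic. Choose $\xi\in CH^1(\ov{X})$ so that $y'=y-\wh{L}^{d-1}\xi$
is orthogonal to $CH^1(\ov{X})$. Pairing with locally constant
functions shows that $\omega(y')=0$. Hence $y'$ is also orthogonal to
the image of $a$, and $y'\equiv 0$. Uniqueness follows from
nondegeneracy.
\end{proof}

We shall need all connected regular schemes $Z$ projective over $\Z$,
both the {\em horizontal} ones, which are flat, and the {\em vertical}
ones, which lie over a single prime $q$. For horizontal $Z$ let
$F^p(Z)\subset\wh{CH}^p(Z)$ be the kernel of $\omega$. For vertical $Z$
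let $F^p(Z)=CH^p(Z)$ and $\wh{\deg}=\log q\cdot\deg$.

In either case $F^*(Z)$ is a module over the ordinary Chow ring
$CH^*(Z)$. Any morphism $h:Z'\to Z$ induces maps $h^*$ and $h_*$ on
these modules. No smoothness is needed for $h_*$, because the equation
$dd^cg+\delta=0$ is preserved by direct images of currents. The
projection formulas
\begin{equation}
\label{proj}
h_*(h^*x\cdot\alpha')=x\cdot h_*\alpha',\qquad
h_*(x'\cdot h^*\alpha)=h_*x'\cdot\alpha
\end{equation}
hold for $x,x'$ in $F^*$ and $\alpha,\alpha'$ in $CH^*$ (see
\cite[\S\S 3--4]{GS1} and \cite[\S 6.2]{BKK}).

Let $N^p(Z)\subset F^p(Z)$ be the subspace orthogonal to $CH^*(Z)$. By
(\ref{proj}) these subspaces are preserved by $h^*$ and $h_*$. A class
$x\in\wh{CH}^p(X)$ with $x\equiv 0$ is orthogonal to every $a(\eta)$,
so it has zero curvature and lies in $N^p(X)$.

\begin{lemma}
\label{ends}
If $p\lequ 1$ or $p\gequ\dim Z$, then $N^p(Z)=0$ and $CH^p(Z)$ has
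finite dimension.
\end{lemma}

\begin{proof}
The case $p=0$ is clear, and $\Pic(Z)$ is finitely generated. Over a
finite field, numerically trivial divisors and zero-cycles of degree
zero are torsion. This settles the vertical case. If $Z$ is horizontal
of dimension at least two, $N^1(Z)=0$ by Moriwaki's theorem.

It remains to show that $\wh{\deg}$ is bijective on
$\wh{CH}^{\dim Z}(Z)$ for horizontal $Z$. For the spectrum of a ring of
integers $\O_K$ this follows from the finiteness of the class number
and Dirichlet's unit theorem. In general, each closed point of $Z$ lies
in the image of a morphism $h:\Spec\O_K\to Z$, and each such image
meets all components of $Z(\C)$. So $\wh{CH}^{\dim Z}(Z)$ is spanned by
the classes $h_*a(1)$. These are all proportional, since each is given
by a measure with the same mass on every component of $Z(\C)$.
\end{proof}

By de Jong's theorem \cite[Thms.\ 4.1 and 8.2]{dJ}, an integral
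projective scheme over $\Z$ has a regular projective alteration. In the
horizontal case one can also arrange that all fibers of the alteration
have strict normal crossings.

\begin{thm}
\label{nondeg}
If $CH_0(X_{\C})$ is supported on a curve, then $N^2(X)=N^d(X)=0$ and
$CH^2(X)$ has finite dimension.
\end{thm}

\begin{proof}
The scheme $X\times_{\Z}X$ need not be regular, so we first explain how
its cycles act on $F^*(X)$. Two remarks are needed. By (\ref{proj}),
$h_*h^*$ is multiplication by $\deg h$ if $h$ is an alteration, and is
zero if $h$ lowers dimension. Secondly, let $g$ be a morphism from $Z$
to a projective scheme and let $Z_0$ be a regular alteration of $g(Z)$.
After $Z$ is replaced by a regular alteration, $g$ factors through
$Z_0$.

For an integral $\Gamma\subset X\times_{\Z}X$ of dimension $d+1$,
choose a regular alteration $(s,t):Z\to\Gamma$ of degree $n$ and put
$\Gamma_*x=n^{-1}t_*s^*x$. Extend this linearly to cycles. The remarks
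show that the choice of $Z$ is immaterial, and that
$t_*s^*=(g_*[Z])_*$ for every morphism $g=(s,t):Z\to X\times_{\Z}X$
with $Z$ regular of dimension $d+1$.

A cycle which is rationally trivial is a combination of cycles $g_*E$,
where now $Z$ is regular of dimension $d+2$ and $E$ is a principal
divisor on $Z$. Applying (\ref{proj}) to alterations of the components
of $E$ gives
\[
(g_*E)_*x=t_*(s^*x\cdot E)=0.
\]
Thus $CH_{d+1}(X\times_{\Z}X)$ acts on $F^*(X)$, and the diagonal
$\Delta$ acts as the identity.

According to \cite[Prop.\ 1]{BS}, a multiple of the diagonal of
$X_{\C}$ is rationally equivalent to a cycle supported on
$(\text{curve})\times X_{\C}$ plus one supported on
$X_{\C}\times(\text{divisor})$. Specialize this relation to $\ov{\Q}$,
take its norm to $\Q$, and pass to closures in $X\times_{\Z}X$. The
relation then holds up to a cycle lying over finitely many primes. We
add the fibers over these primes to the divisor and obtain
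\begin{equation}
\label{BS}
\Delta=\Gamma_1+\Gamma_2\quad\text{in }CH_{d+1}(X\times_{\Z}X).
\end{equation}
Here $\Gamma_1$ is supported on $V\times X$ and $\Gamma_2$ on
$X\times W$, for closed subsets $V,W\subset X$ with $\dim V\lequ 2$ and
$\dim W\lequ d$.

On $N^2(X)$, the action of a component of $\Gamma_1$ factors through
$N^2(Z_0)$ with $\dim Z_0\lequ 2$. The action of a component of
$\Gamma_2$ factors through classes of dimension $d-1$ in $N^*(Z_0)$
with $\dim Z_0\lequ d$, and these have codimension at most one. By
Lemma \ref{ends} both actions are zero, so $N^2(X)=0$.

On $N^d(X)$ we use the transpose of (\ref{BS}). The intermediate groups
are now $N^d(Z_0)$ with $\dim Z_0\lequ d$, and classes of dimension one
in $N^*(Z_0)$ with $\dim Z_0\lequ 2$. These vanish as well.

Finally, the same construction gives an action on $CH^*(X)$, and
(\ref{BS}) factors the identity of $CH^2(X)$ through a finite
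dimensional space.
\end{proof}

\begin{cor}
\label{low}
Part {\em (ii)} of Theorem \ref{main} holds.
\end{cor}

\begin{proof}
For $p=0$ use Lemma \ref{ends} and $\wh{\deg}(\wh{L}^{d+1})>0$. For
$p=1$, Moriwaki's theorem leaves only surjectivity to be proved, and
this follows from Lemma \ref{div}(c) and $N^d(X)=0$.
\end{proof}

\section{The Hodge index inequality in codimension two}
\label{two}

In this section $d\gequ 3$, and $X$ is arbitrary until we say
otherwise. We study the form
\[
Q(x,y)=(x\cdot y\cdot\wh{L}^{d-3}),\qquad Q(x)=Q(x,x),
\]
on $\wh{CH}^2(X)$. Each place of $\Q$ contributes a local inequality.
At infinity it is K\"unnemann's theorem \cite[Thm.\ 1.2]{K1}: if $\eta$
is a $(1,1)$-form with $\mu^{d-2}\wedge dd^c\eta=0$, then
\begin{equation}
\label{arch}
Q(a(\eta))\gequ 0,\quad\text{with equality only if }dd^c\eta=0.
\end{equation}
At a prime we use the next result, whose proof is postponed to Section
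\ref{vert}. A cycle $v$ contained in closed fibers is called vertical
and is identified with the arithmetic class $(v,0)$.

\begin{thm}
\label{local}
Let $v$ be a real cycle of codimension two on $X$ contained in the
fiber over a prime $q$. Assume that $(v\cdot L^{d-2}\cdot Y)=0$ for
every irreducible component $Y$ of that fiber. Then
$(v^2\cdot L^{d-3})\gequ 0$. If equality holds, then
$(v\cdot\Sigma)=0$ for every surface $\Sigma$ in the fiber.
\end{thm}

The global contribution comes from N\'eron--Tate heights. Their use for
algebraically trivial cycles goes back to Bloch \cite{B} and
K\"unnemann \cite{K2}. We give the argument in the form we need.

For $z\in A^p$ we can write $z_{\Q}=\Gamma_*D$. Here $C$ is a smooth
projective curve over $\Q$, not necessarily connected, with Jacobian
$J$, $\Gamma$ is an integral combination of subvarieties of codimension
$p$ in $C\times X_{\Q}$, and $D\in J(\Q)\otimes\R$. Let $\mathfrak{C}$
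be a regular projective model of $C$. By \cite{F} and \cite{H}, $D$
extends to a class $\wh{D}\in F^1(\mathfrak{C})$ such that
\[
(\wh{D}\cdot E)=-[D,E_{\Q}]
\]
for every divisor $E$ of degree zero on each component of $C$. The
bracket denotes the suitably normalized N\'eron--Tate pairing of the
principal polarization, which is positive definite.

Take closures of the components of $\Gamma$ in $\mathfrak{C}\times X$
and let them act on $\wh{D}$ through regular alterations, as in Section
\ref{diag}. We get a class $f\in F^p(X)$ with $f_{\Q}=z_{\Q}$, which we
call an {\em orthogonal lift} of $z_{\Q}$. By (\ref{proj}),
\begin{equation}
\label{NT}
(f\cdot y)=-[D,{}^t\Gamma_*y_{\Q}]\qquad\text{for all }y\in A^{d+1-p}.
\end{equation}
In particular $f$ is orthogonal to all vertical cycles. Since $z-f$ is
zero on the generic fiber, we have
\begin{equation}
\label{split}
z=f+v+a(\eta)
\end{equation}
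with $v$ vertical. Summands of different kinds in such decompositions
are orthogonal to each other, even after multiplication by powers of
$\wh{L}$.

\begin{prop}
\label{horiz}
Let $f$ be an orthogonal lift of codimension two, and assume that
$(f\cdot\wh{L}^{d-2}\cdot f')=0$ for all orthogonal lifts $f'$ of
codimension one. Then $Q(f)\gequ 0$. If $Q(f)=0$, then $(f\cdot f')=0$
for all orthogonal lifts $f'$ of codimension $d-1$.
\end{prop}

\begin{proof}
Keep the notation above. Let $P$ and $P^{\vee}$ be the Picard and
Albanese varieties of $X_{\Q}$, and consider the homomorphisms
\[
\psi=L^{d-2}\Gamma_*:J\to P^{\vee},\qquad
\lambda=L^{d-1}:P\to P^{\vee},\qquad
\psi'={}^t\Gamma_*L^{d-2}:P\to J.
\]
The classical hard Lefschetz theorem shows that $\lambda$ is an
isogeny. Define
\[
\theta_1=\psi'\lambda^{-1}\psi,\qquad
\theta_0={}^t\Gamma_*L^{d-3}\Gamma_*-\theta_1
\]
in $\mathrm{End}(J)\otimes\Q$. By (\ref{NT}),
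$Q(f)=-[D,\theta_0D]-[D,\theta_1D]$.

These endomorphisms act on $H_1(J(\C),\Q)=H^1(C(\C),\Q)$ by the same
formulas. For $\alpha\in H^{1,0}(C)$ write
$\Gamma_*\alpha=\beta+\mu\gamma$, where $\beta$ is primitive of type
$(2,1)$ and $\gamma$ has type $(1,0)$. Then
$\lambda^{-1}\psi\alpha=\gamma$, and hence
\[
i\int_{C(\C)}\theta_0\alpha\wedge\ov{\alpha}
=i\int_{X(\C)}\beta\wedge\ov{\beta}\wedge\mu^{d-3},\qquad
i\int_{C(\C)}\theta_1\alpha\wedge\ov{\alpha}
=i\int_{X(\C)}\gamma\wedge\ov{\gamma}\wedge\mu^{d-1}.
\]
By the Hodge--Riemann relations the first number is negative unless
$\beta=0$, and the second is positive unless $\gamma=0$. So $-\theta_0$
and $\theta_1$ are fixed by the Rosati involution and their minimal
polynomials have only nonnegative roots. They therefore act on
$J(\Q)\otimes\R$ as positive semidefinite self-adjoint operators.
Moreover $\theta_1-\theta_0$ and $\Gamma_*$ have the same kernel on
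$H^1(C(\C),\Q)$.

Apply the hypothesis to an orthogonal lift of $\lambda^{-1}\psi D$.
By (\ref{NT}) it gives $[D,\theta_1D]=0$. Thus $\theta_1D=0$ and
$Q(f)=-[D,\theta_0D]\gequ 0$.

If $Q(f)=0$ then also $\theta_0D=0$. So $D\in J_0(\Q)\otimes\R$, where
$J_0$ is the abelian subvariety on which $\theta_1-\theta_0$ vanishes.
Let $f'$ be an orthogonal lift of codimension $d-1$, built from
$(C',\Gamma',D')$. The homomorphism ${}^t\Gamma'_*\Gamma_*$ kills the
first homology of $J_0$, so it kills $J_0$. Formula (\ref{NT}) for $f'$
now gives $(f\cdot f')=0$.
\end{proof}

Put
\[
\cB=\wh{L}\cdot\wh{CH}^1(X)+A^2,\qquad
\cB'=\wh{L}^{d-2}\cdot\wh{CH}^1(X)+A^{d-1}.
\]
We pass from $A^2$ to $\cB$ by splitting off a divisor. Related
decompositions appear in \cite[\S 3]{T} and \cite{Z2}.

\begin{thm}
\label{global}
Let $X$ be any arithmetic variety with $d\gequ 3$, and let $\ov{M}$ be
arithmetically ample. If $x\in\cB$ and $\wh{L}^{d-2}x\equiv 0$, then
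$Q(x)\gequ 0$. If $Q(x)=0$, then $x$ is orthogonal to $\cB'$.
\end{thm}

\begin{proof}
Write $x=\wh{L}\xi+z$ with $z\in A^2$. Pairing with $\nu\wh{L}^{d-2}$
shows that $\xi\in\nu^{\perp}$. Since $\wh{L}A^1\subset A^2$, Lemma
\ref{div}(b) allows us to assume that $\xi$ is orthogonal to $A^1$.
Then $\wh{L}^{d-2}z$ is orthogonal to $A^1$. Expanding
$Q(z)=Q(x-\wh{L}\xi)$, we also find
\begin{equation}
\label{sum}
Q(x)=Q(z)-\langle\xi,\xi\rangle.
\end{equation}

Decompose $z$ as in (\ref{split}), and let $v_q$ be the part of $v$
over the prime $q$. We pair $\wh{L}^{d-2}z$ with three kinds of
elements of $A^1$. Orthogonal lifts give the hypothesis of Proposition
\ref{horiz} for $f$. Components of fibers give the hypothesis of
Theorem \ref{local} for each $v_q$. The classes $a(h)$ give
$\mu^{d-2}\wedge dd^c\eta=0$. By (\ref{sum}),
\[
Q(x)=Q(f)+\sum_qQ(v_q)+Q(a(\eta))+\bigl(-\langle\xi,\xi\rangle\bigr).
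\]
Every term on the right is nonnegative, the last two by (\ref{arch})
and Lemma \ref{div}(a).

Suppose that all the terms vanish. Then $\xi\in\R\nu\subset A^1$, so we
may take $\xi=0$ and $x=z$. Let $y=f'+v'+a(\eta')$ be an element of
$A^{d-1}$. We have
\[
(x\cdot y)=(f\cdot f')+(v\cdot v')+(a(\eta)\cdot a(\eta')),
\]
and the three equality statements show that each summand is zero. By
assumption $x$ is also orthogonal to $\wh{L}^{d-2}\wh{CH}^1(X)$.
\end{proof}

\begin{lemma}
\label{generic}
Suppose that $CH_0(X_{\C})$ is supported on a surface. Then
$\cB'=\wh{CH}^{d-1}(X)$, and $\cB$ consists of all $x$ whose class in
$H^4(X(\C),\R)$ lies in $L\cdot H^2(X(\C),\R)$.
\end{lemma}

\begin{proof}
With rational coefficients, homological and algebraic equivalence agree
in codimensions $2$ and $d-1$. In codimension $2$ this is
\cite[Thm.\ 1]{BS}: the decomposition of the diagonal factors the
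identity through divisors and zero-cycles on smooth projective
varieties. The transposed decomposition does the same in codimension
$d-1$. The statement descends from $\C$ to $\ov{\Q}$ by specialization.

Let $z$ be a cycle on $X_{\Q}$ of codimension $p\in\{2,d-1\}$ whose
class is $L^{p-1}\gamma$. For $p=d-1$ every cycle has this property, by
hard Lefschetz. Since $L^{p-1}$ is injective on $H^2$, the class
$\gamma$ is rational of type $(1,1)$. It therefore comes from a
$\Q$-divisor $E$ over $\ov{\Q}$, which we may replace by its Galois
average. A multiple of $z-L^{p-1}E$ is then algebraically trivial. The
case of real coefficients follows by linearity.
\end{proof}

For $d=3$ the spaces $\cB$ and $\cB'$ coincide, which gives the
following.

\begin{cor}
If $X_{\C}$ is a union of uniruled threefolds, then
$\wh{\deg}(x^2)\gequ 0$ for every $x\in\wh{CH}^2(X)$ with $\wh{L}x=0$,
and equality holds exactly when $x\equiv 0$.
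\end{cor}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{low} we may assume that $p=2$ and $d\gequ 3$. Theorem
\ref{global}, Lemma \ref{generic} and the vanishing of $N^2(X)$
together give
\begin{equation}
\label{strict}
Q(x)>0\quad\text{whenever}\quad 0\ne x\in\cB,\ \ \wh{L}^{d-2}x\equiv 0.
\end{equation}
This proves (b) when $\cB=\wh{CH}^2(X)$. Part (b) implies the
injectivity in (a), and for $d=3$ the map in (a) is the identity. We
have thus proved (i) and the second assertion of (iii).

For the first assertion of (iii), note that scaling the metric replaces
$\wh{L}$ by $\wh{L}_t=\wh{L}+t\nu$, which is arithmetically ample for
$t\gequ 0$. The space $\cB$ does not change, while $Q$ becomes
\begin{equation}
\label{scale}
Q_t(x,y)=Q(x,y)+\frac{(d-3)\,t}{2}\int_{X(\C)}
\omega(x)\,\omega(y)\,\mu^{d-4}.
\end{equation}

By Theorem \ref{nondeg}, $CH^2(\ov{X})$ has finite dimension. Let $\cC$
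be the subspace of $CH^2(\ov{X})$ which is $Q$-orthogonal to
$\cB\cap CH^2(\ov{X})$. Pairing $c\in\cC$ with $a(\eta)$ for harmonic
$\eta$ shows that the harmonic form $\omega(c)\mu^{d-3}$ vanishes.
Consequently $c$ is $Q$-orthogonal to all $a(\eta)$, and hence to
$\cB$. Now (\ref{strict}) gives $\cB\cap\cC=0$, and a dimension count
yields
\[
\wh{CH}^2(X)=\cB\oplus\cC.
\]

Since $\omega(c)$ is primitive, (\ref{scale}) shows that this
decomposition is orthogonal for every $Q_t$. In particular
$\wh{L}_t^{d-2}c\equiv 0$ for $c\in\cC$. By Lemma \ref{generic},
$\omega$ is injective on $\cC$. The Hodge--Riemann relations and
(\ref{scale}) therefore make $Q_t$ positive definite on $\cC$ for large
$t$.

Finally, let $x=b+c$ be a nonzero class killed by $\wh{L}_t^{d-2}$.
Then $\wh{L}_t^{d-2}b\equiv 0$, and (\ref{strict}) for $\wh{L}_t$ gives
$Q_t(x)=Q_t(b)+Q_t(c)>0$.
\end{proof}

\section{The index theorem for vertical cycles}
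\label{vert}

It remains to prove Theorem \ref{local}. The question is local, so we
work with regular projective flat schemes over the localization $R$ of
a ring of integers at a maximal ideal. Intersection numbers involving a
vertical cycle are taken to be degrees of zero-cycles on the special
fiber. This changes them only by a positive constant.

We begin with a normal crossings fiber in relative dimension three,
where the computation is of the kind used in \cite{RZ} and \cite{BGS}.
Reaching this case by an alteration destroys the ampleness of $L$. As
in the work of de Cataldo and Migliorini \cite{dCM}, we restore it by a
perturbation, and the main task is to estimate the resulting error.
Higher dimensions are then handled by hypersurface sections.

Let $Z'$ be regular of relative dimension three, with a connected
special fiber $\Phi=\sum m_iY_i$ whose support has strict normal
crossings. The letter $S$ will run over the connected components of the
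surfaces $Y_i\cap Y_j$, $i<j$. In a sum over $S$, the indices $i,j$ are
those belonging to $S$. The $Y_i$ and the $S$ are the vertices and
edges of a connected graph.

Put $U=\bigoplus_i\Pic(Y_i)\otimes\R$. As the residue field is finite,
these are the real N\'eron--Severi groups. Every $2$-cycle on $\Phi$
has the form $y(u)=\sum m_i\,\iota_{i*}u_i$ with $u\in U$, where
$\iota_i$ is the inclusion of $Y_i$. Set $w_S=(u_i-u_j)|_S$. Because
$\O(\Phi)$ is trivial,
\[
y(u)|_{Y_i}=\sum_{j\ne i}m_j\,\bigl[(u_j-u_i)|_{Y_i\cap Y_j}\bigr]
\]
as a $1$-cycle class on $Y_i$. It follows that
\begin{equation}
\label{Dir}
(y(u)\cdot y(u'))=-\sum_Sm_im_j\,(w_S\cdot w'_S)_S.
\end{equation}
Likewise, if $H$ is an ample real class and $D=\sum t_im_iY_i$, then
\begin{equation}
\label{energy}
\cE_H(D):=-(D^2\cdot H^2)=\sum_Sm_im_j\,(t_i-t_j)^2\,(H^2)_S.
\end{equation}
Thus $\cE_H$ is positive definite on vertical divisors modulo $\R\Phi$.

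\begin{lemma}
\label{snc}
Let $y$ be a $2$-cycle on $\Phi$ with $(y\cdot H\cdot Y_i)=0$ for all
$i$. Then $y=y(u)$ for some $u$ such that $(w_S\cdot H)_S=0$ for every
$S$. In particular $(w_S^2)_S\lequ 0$ for every $S$, and
$(y^2)\gequ 0$.
\end{lemma}

\begin{proof}
Define $G(u,u')=\sum m_i(u_i\cdot u'_i\cdot H)_{Y_i}$. For each $S$ let
$r_S\in U$ have entries $m_j[S]$ on $Y_i$, $-m_i[S]$ on $Y_j$, and zero
elsewhere. Then
\[
y(r_S)=0,\qquad G(u,r_S)=m_im_j\,(w_S\cdot H)_S.
\]
So we must make $u$ orthogonal to the span $U_1$ of the $r_S$ by adding
an element of $U_1$.

A vertical divisor $D=\sum t_im_iY_i$ restricts to the element
$r_D=\sum_S(t_j-t_i)\,r_S$ of $U_1$. For any $u$ with $y(u)=y$ we have
$G(u,r_D)=(y\cdot H\cdot D)=0$.

Let $U_0\subset U_1$ be defined by the conditions
$(r_i\cdot H^2)_{Y_i}=0$ for all $i$. Every $r\in U_1$ satisfies
$\sum m_i(r_i\cdot H^2)_{Y_i}=0$. By (\ref{energy}) we can therefore
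find $D$ with $r-r_D\in U_0$. Hence it is enough to make $u$ orthogonal
to $U_0$. This can be done because $G$ is negative definite on $U_0$,
by the Hodge index theorem on the threefolds $Y_i$.

The last assertion follows from (\ref{Dir}) and the Hodge index theorem
on the surfaces $S$.
\end{proof}

We return to a regular $X$ over $R$, of any relative dimension
$d\gequ 3$, with its ample class $L$. Let $Z\subset X$ be an integral
closed subscheme, flat of relative dimension three. Choose a regular
alteration $\pi:Z'\to Z$ whose special fiber has strict normal
crossings. By Stein factorization, each connected component $\Phi$ of
this fiber is the special fiber of $Z'$ over a discrete valuation ring
$R'\supset R$ with geometrically irreducible generic fiber. We fix
$\Phi$ and use the notation above. For $Y\subset\Phi$, put
$\delta(Y)=\dim\pi(Y)$.

\begin{lemma}
\label{conn}
For $k=0,1,2$, the graph whose vertices are the $Y_i$ with
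$\delta(Y_i)\gequ k$ and whose edges are the $S$ with
$\delta(S)\gequ k$ is connected.
\end{lemma}

\begin{proof}
Cut $Z'$ successively by the pullbacks of $k$ sections of high powers
of $M$ on $X\otimes R'$. By prime avoidance, we choose each section so
that it does not vanish identically on any irreducible component of the
intersection of the earlier ones with a $Y_i$ or an $S$. This
constrains only the reduction of the section, and the sections with a
given reduction are Zariski dense. By Bertini's theorem we may thus
also require that the generic fiber of the common zero set $T$ be
geometrically irreducible.

The special fiber of $T$ has dimension $3-k$, so $T$ has no vertical
component. Zariski's connectedness theorem shows that $T\cap\Phi$ is
connected. Since $M$ is ample, $T$ meets $Y_i$ exactly when
$\delta(Y_i)\gequ k$, and meets $S$ exactly when $\delta(S)\gequ k$.
\end{proof}

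\begin{prop}
\label{pull}
Let $v$ be a vertical cycle of codimension two on $X$ such that
$(v\cdot L\cdot Y)=0$ for every component $Y$ of the special fiber of
$Z$. Then $(v^2\cdot Z)\gequ 0$. If equality holds, then
$(v\cdot\Sigma)=0$ for every surface $\Sigma$ in the special fiber of
$Z$.
\end{prop}

\begin{proof}
Let $y$ be the part of $\pi^*v$ supported on $\Phi$. The sum of the
numbers $(y^2)$ over all $\Phi$ is $\deg(\pi)\,(v^2\cdot Z)$, and each
$\Sigma$ is the image of a surface in some $\Phi$. So it suffices to
prove that $(y^2)\gequ 0$, and that $y$ is orthogonal to all
$2$-cycles on $\Phi$ if $(y^2)=0$.

Choose an ample class $H$ on $Z'$. For $0<\e\lequ 1$ put
$L_{\e}=\pi^*L+\e H$ and $\cE_{\e}=\cE_{L_{\e}}$. Below, $K$ denotes
various positive constants independent of $\e$ and $D$. Since
$((\pi^*L)^3\cdot\Phi)>0$, some component $Y_0$ has $\delta(Y_0)=3$. We
normalize vertical divisors $D=\sum t_im_iY_i$ modulo $\Phi$ by
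$t_0=0$.

We have $(L_{\e}^2)_S\gequ\e^{2-\delta(S)}/K$. Join $Y_i$ to $Y_0$ by a
path in the graph of Lemma \ref{conn}, for
$k=k_i:=\min(\delta(Y_i),2)$. Then (\ref{energy}) gives
\begin{equation}
\label{Poinc}
t_i^2\lequ K\,\e^{k_i-2}\,\cE_{\e}(D).
\end{equation}

Consider the linear form $b_{\e}(D)=(y\cdot L_{\e}\cdot D)$, which
vanishes on $\Phi$. By the projection formula and the hypothesis on
$v$,
\[
b_{\e}(D)=\e\sum_it_im_i\,\bigl(v\cdot\pi_*(H\cdot Y_i)\bigr).
\]
The $2$-cycle $\pi_*(H\cdot Y_i)$ is zero unless $k_i=2$. Hence
(\ref{Poinc}) implies
\[
b_{\e}(D)^2\lequ K\e^2\,\cE_{\e}(D).
\]

Let $D_{\e}$ be the normalized vertical divisor with
$(D_{\e}\cdot D\cdot L_{\e}^2)=b_{\e}(D)$ for all $D$. Then
$\cE_{\e}(D_{\e})=-b_{\e}(D_{\e})$, so that
\begin{equation}
\label{small}
\cE_{\e}(D_{\e})\lequ K\e^2.
\end{equation}
Lemma \ref{snc} applies to the cycle $y_{\e}=y-L_{\e}D_{\e}$ and the
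ample class $L_{\e}$. With the classes $w_S=w_S(\e)$ which it provides,
we get
\begin{equation}
\label{limit}
0\lequ-\sum_Sm_im_j\,(w_S^2)_S=(y_{\e}^2)=(y^2)+\cE_{\e}(D_{\e}).
\end{equation}
Letting $\e\to 0$ proves that $(y^2)\gequ 0$.

Now suppose $(y^2)=0$. By (\ref{small}) and (\ref{limit}),
$-(w_S^2)_S\lequ K\e^2$ for each $S$. For a fixed divisor class $c$ on
$S$, the Cauchy--Schwarz inequality on the orthogonal complement of
$L_{\e}$ gives
\[
(w_S\cdot c)_S^2\lequ-(w_S^2)_S
\left(\frac{(c\cdot L_{\e})_S^2}{(L_{\e}^2)_S}-(c^2)_S\right).
\]
The last factor is at most $K/\e$. Indeed, $(L_{\e}^2)_S\gequ\e/K$ if
$\delta(S)\gequ 1$, while $L_{\e}|_S=\e H|_S$ if $\delta(S)=0$.
Therefore $w_S\to 0$. By (\ref{Dir}), $(y_{\e}\cdot y')\to 0$ for every
$2$-cycle $y'$ on $\Phi$.

By (\ref{Poinc}) and (\ref{small}), the coefficients of $D_{\e}$
satisfy $t_i^2\lequ K\e^{k_i}$. They tend to zero unless
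$\delta(Y_i)=0$, in which case they stay bounded and
$L_{\e}|_{Y_i}=\e H|_{Y_i}$. So
$(L_{\e}\cdot D_{\e}\cdot y')\to 0$ as well, and we conclude that
$(y\cdot y')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Localize at $q$ and fix a surface $\Sigma$ in the special fiber. We are
free to enlarge the residue field by an unramified extension of $R$.
This preserves regularity and the conclusion, and it preserves the
hypothesis on $v$ by the projection formula. So we may assume that all
components $Y$ of the special fiber are geometrically irreducible.

Choose successively $d-3$ sections of high powers of $M$ on the special
fiber, each general among those vanishing on $\Sigma$, enlarging the
residue field if necessary. At each step we cut geometrically
irreducible varieties of dimension at least four by a linear system
which is an immersion off $\Sigma$. By Bertini's theorem each
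intersection is geometrically irreducible off $\Sigma$. Its components
have dimension at least three, so none of them lies in $\Sigma$. The
common zero set therefore meets every $Y$ in an irreducible threefold.

Lift the sections to $X$. Their zero cycle $\sum n_{\alpha}Z_{\alpha}$
has positive coefficients and is equivalent to a positive multiple of
$L^{d-3}$. Each $Z_{\alpha}$ is flat of relative dimension three. Each
component of its special fiber is equivalent to a positive multiple of
$L^{d-3}\cdot Y$ for some $Y$. Thus Proposition \ref{pull} applies to
every $Z_{\alpha}$, and $(v^2\cdot L^{d-3})\gequ 0$.

If equality holds, then $(v^2\cdot Z_{\alpha})=0$ for all $\alpha$.
Since $\Sigma$ lies in one of the $Z_{\alpha}$, the proposition gives
$(v\cdot\Sigma)=0$.
\end{proof}

\medskip
\noindent
{\bf Example.} Suppose that over $\Z_{(q)}$ the scheme $X$ is the
hypersurface
\[
g(x_1,\ldots,x_4)+q\,x_0^n=0
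\]
in $\P^4$, where the form $g$ of degree $n$ defines a smooth surface
$S$ modulo $q$. This scheme is regular, and its special fiber is the
cone over $S$. Let $v$ be the cone over a divisor $c$ of degree zero on
$S$. Blowing up the vertex gives a fiber with two components, of
multiplicities $1$ and $n$, which meet along $S$. Formula (\ref{Dir})
yields
\[
\wh{\deg}(v^2)=-n\,(c^2)_S\,\log q.
\]
For $n=4$ the generic fiber is a Fano threefold. The positive definite
space in Theorem \ref{main}(i) then contains the primitive
N\'eron--Severi lattice of a K3 surface in characteristic $q$, with its
form multiplied by $-4\log q$.

\end{document}
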